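\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathrm{Tr}\,}
\newcommand{\proof}{\noindent\textsc{Proof.} }
\newcommand{\qed}{\hfill{\small Q.E.D.}\par\medskip}
\newcommand{\step}[1]{\par\medskip\noindent\textsc{Step #1.} }

\begin{document}

\title{\scshape Persistence exponents for Gaussian fields\\
with a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the probability that a centered stationary Gaussian field on
$\Z^d$ or $\R^d$ stays nonnegative on a convex set of linear size $L$,
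when the origin lies outside its spectrum. For a regular spectral
measure of compact support, we prove that the logarithm of this
probability, divided by $L^{d+1}$, has a finite nonzero limit. The
limit depends on the measure only through its support. For a sequence
whose spectrum is the complement of $(-\alpha,\alpha)$, it equals
$\frac12\log\cos\frac\alpha2-\frac{\pi-\alpha}4\tan\frac\alpha2$. We
also find the constant in the $n\log n$ law for sequences whose
spectral density has a power-law zero. The proofs reduce persistence
to a generating function given by a determinant.
\end{abstract}

\section{Introduction}

How long can a random signal keep its sign? For centered stationary
Gaussian processes the question was studied by Slepian \cite{sl} and
by Newell and Rosenblatt \cite{nr}, and it recurs in statistical
physics under the name of persistence \cite{bms}. The law of such a
process $f$ is encoded in its spectral measure $\rho$. One would
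therefore like to read off from $\rho$ how
\[
  P(L)=\prob\,(f\ge 0 \text{ on } [0,L])
\]
decays as $L\to\infty$. The order of decay is largely decided by the
behavior of $\rho$ near the origin.

\subsection{Processes without a gap}

If the covariance is nonnegative, Slepian's inequality makes $\log P$
superadditive, so $L^{-1}\log P(L)$ converges. Sign conditions on the
covariance were later replaced by spectral ones. Feldheim and Feldheim
\cite{ff} obtained exponential upper and lower bounds when the spectral
density is bounded above and below near the origin. Feldheim, Feldheim
and Mukherjee \cite{ffm} proved, under mild conditions, that the
exponential rate exists when the density has a finite positive value
there.

When the density vanishes at the origin, the decay is faster. For
sequences with density comparable to $|k|^\gamma$, $\gamma>0$,
Feldheim, Feldheim and Nitzan \cite{ffn} showed that $-\log P(n)$ is of
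order $n\log n$. The increments of an i.i.d.\ sequence are the simplest
example: there $\gamma=2$, and persistence means that the sequence is
increasing.

\subsection{Processes with a gap}

The extreme case is that of a \emph{spectral gap}, where $\rho$
vanishes on a neighborhood of the origin. Krishna and Krishnapur
\cite{kk} proved $P(n)\ge e^{-Cn^2}$ for sequences whose spectral
measure is not singular, and gave numerical evidence that this order is
attained. Quadratic upper bounds were obtained in \cite{ffn} under
additional assumptions. Feldheim, Feldheim, Jaye, Nazarov and Nitzan
\cite{ffjnn} then proved $P(L)\le e^{-cL^2}$ for every process with a
gap.

These results leave open whether $L^{-2}\log P(L)$ converges, and what
the limit is. To our knowledge it has not been determined for any
process with a gap and a spectral density. The methods of the
exponential regime do not apply, since a decomposition into nearly
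independent blocks produces an exponent linear in $L$. In this paper we
prove convergence for regular spectral measures of compact support, in
discrete and continuous time and in every dimension. For sequences with
a single gap we compute the limit.

The method is adapted from the work of Lebowitz, Lenci and Spohn
\cite{lls} on density fluctuations in ideal quantum gases. They express
the generating function of the number of particles in a subvolume as
the determinant of a truncated convolution operator. They then recover
probabilities from it, by the exponential Chebyshev inequality in one
direction and by a tilted state in the other. For a Gaussian field, a
sum of squares plays the role of the number of bosons, and its
generating function is a determinant of the same kind.

Persistence is not an event about a sum of squares. The point is that
it becomes one, to leading order, once the tilt is allowed to depend on
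the site. A nonnegative field with a gap must be exponentially small,
and we identify its size at each site by convex duality. With this
profile as the tilt, the two bounds match. Cruder forms of the two
estimates are familiar from \cite{ff,ffn,ffjnn}: lower bounds by a
Cameron--Martin shift and a small ball, and upper bounds by nonnegative
test vectors of small variance.

The tilt is exponentially large, so the trace expansion of \cite{lls}
cannot be used to evaluate the determinant. We use instead
submultiplicative Chebyshev constants, an idea of Zaharjuta \cite{z}
that was developed further in \cite{wn}. For a power-law zero the tilt
is only polynomially large, and first-order Szeg\H{o} asymptotics of
the kind used in \cite{lls} are enough.

\section{Main results}

Let $G=\Z^d$ or $G=\R^d$, and let $f$ be a real centered stationary
Gaussian field on $G$, with
\[
  \E f(x)f(y)=\int e^{ik\cdot(x-y)}\,d\rho(k).
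\]
Here $\rho$ is a finite nonzero symmetric measure, on
$(\R/2\pi\Z)^d$ if $G=\Z^d$ and on $\R^d$ otherwise. We denote its
support by $K$. For $G=\R^d$ we assume that $K$ is compact, and we take
the smooth version of $f$. Fix a compact convex set
$\Omega\subset\R^d$ with nonempty interior, and put
\[
  P(L)=\prob\,(f\ge0 \text{ on } L\Omega\cap G).
\]

We call $\rho$ \emph{regular} if the following two conditions hold.
\begin{enumerate}
\item There is a parallelepiped $\Pi$, with nonempty interior and a
vertex at $0$, such that for every $k\in K$ some orthogonal map $O$
gives $k+O\Pi\subset K$.
\item There are $c,\kappa>0$ such that every ball of radius $r\le1$
centered in $K$ has $\rho$-measure at least $cr^\kappa$.
\end{enumerate}
For $d=1$ the first condition says that $K$ is a finite union of
nondegenerate intervals. In any dimension, both conditions hold if $K$
is the closure of a Lipschitz domain and $\rho$ has a density bounded
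below on $K$.

We now define the rate function for $G=\Z^d$. Let
$\Lambda_L=L\Omega\cap\Z^d$, and let $\cp_L$ be the space of sums
\[
  p(k)=\sum_{x\in\Lambda_L}c_x\,e^{ik\cdot x},\qquad c_x\in\R .
\]
We write $\|p\|_K$ for the supremum norm on $K$ and $\|p\|_\rho$ for
the norm of $L^2(\rho)$. Inequalities between vectors are meant
coordinatewise, and $\prec$ is the lexicographic order. For
$x\in\Lambda_L$ set
\begin{align}
  A_L(x)&=\min\{\|p\|_K:\ p\in\cp_L,\ c\ge0,\ c_x\ge1\},
  \label{defA}\\
  \|p\|_L&=\max\Big\{\|p\|_K,\ \sum_{y}A_L(y)|c_y|\Big\},\notag\\
  B_L(x)&=\min\{\|p\|_L:\ p\in\cp_L,\ c_x=1,\ c_y=0
  \text{ for } y\succ x\}.\label{defB}
\end{align}
We show in Section \ref{sec-limit} that, as $L\to\infty$ and $x/L$
tends to an interior point $t$ of $\Omega$, the limits
\begin{equation}
  V(t)=-\lim L^{-1}\log A_L(x),\qquad W(t)=-\lim L^{-1}\log B_L(x)
  \label{defVW}
\end{equation}
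exist and are bounded. The \emph{rate function} is
\begin{equation}
  I(K,\Omega)=\int_\Omega\big(V(t)-W(t)\big)\,dt .\label{defI}
\end{equation}
It involves $\rho$ only through $K$.

\begin{theorem}\label{thm-main}
If $\rho$ is regular, the limit
\[
  I=-\lim_{L\to\infty}\frac{\log P(L)}{L^{d+1}}
\]
exists and is finite. It equals $I(K,\Omega)$ for $G=\Z^d$, and
$\lim_{\delta\to0}\delta^{-d-1}I(\delta K,\Omega)$ for $G=\R^d$. In
both cases $I>0$ if and only if $0\notin K$.
\end{theorem}

In the next two statements $G=\Z$ and $\Omega=[0,1]$.

\begin{theorem}\label{thm-arc}
Let $0<\alpha<\pi$, and let $\rho$ be regular with
$K=\{\alpha\le|k|\le\pi\}$. Then
\[
  \log P(n)=-\Big[\frac{\pi-\alpha}{4}\tan\frac\alpha2
  -\frac12\log\cos\frac\alpha2\Big]\,n^2+O(n\log n).
\]
\end{theorem}

For instance, if the spectrum is the upper half of the frequency range,
the exponent is $\pi/8+(\log2)/4\approx0.566$.

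\begin{theorem}\label{thm-power}
Let $d\rho=w(k)\,dk/2\pi$, where $w$ is bounded and positive almost
everywhere on $K$. Suppose that
$C^{-1}|k|^\gamma\le w(k)\le C|k|^\gamma$ near $0$, with $\gamma>0$.
Then
\[
  \lim_{n\to\infty}\frac{\log P(n)}{n\log n}=-\frac{\gamma|K|}{4\pi}.
\]
\end{theorem}

We make no claim about gaps when $\rho$ is not regular, or when $K$ is
unbounded. In the latter case the decay can be much faster than
quadratic \cite{ffn}. We evaluate (\ref{defI}) in closed form only for
a single arc.

Theorem \ref{thm-main} is proved in Sections
\ref{sec-ld}--\ref{sec-limit} for $\Z^d$ and in Section \ref{sec-cont}
for $\R^d$. Theorem \ref{thm-arc} is proved in Section \ref{sec-arc},
and Theorem \ref{thm-power} in Appendix \ref{app-power}. Throughout,
$L\ge2$ in all estimates, and the positive constants $c,C$ do not
depend on $L$ or $n$.

\section{Large deviations in the sign}\label{sec-ld}

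We first reduce persistence to a generating function. Let $X$ be any
centered Gaussian vector in $\R^N$ with invertible covariance $\Sigma$.
Write $\|x\|_*^2=x\cdot\Sigma^{-1}x$. For $b\in(0,\infty)^N$ let
$D_b=\mathrm{diag}(b)$, and define
\begin{equation}
  Z(b)=\E\exp\Big(-\sum_j\frac{X_j^2}{2b_j^2}\Big),\qquad
  \widetilde\prob_b(d x)=\frac{e^{-\sum_jx_j^2/2b_j^2}}{Z(b)}\,
  \prob(X\in dx).
\end{equation}
The relevant choice of $b$ is the vector $a$ with coordinates
\begin{equation}
  a_j=\min\big\{(c\cdot\Sigma c)^{1/2}:\ c\ge0,\ c_j\ge1\big\}>0 .
  \label{defa}
\end{equation}

\begin{lemma}\label{lem-det}
We have $Z(b)=\det(1+D_b^{-1}\Sigma D_b^{-1})^{-1/2}$, and
$Z(b)\le Z(\lambda b)\le\lambda^NZ(b)$ for $\lambda\ge1$. Under
$\widetilde\prob_b$ the vector $X$ is centered Gaussian, and $X_j$ has
variance at most $b_j^2$.
\end{lemma}

\begin{theorem}\label{thm-gen}
Let $G=\Z^d$, let $\rho$ be regular, and let $X=f|_{\Lambda_L}$. Then
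\[
  \lim_{L\to\infty}L^{-d-1}\log Z(a)=-I(K,\Omega),
\]
and $I(K,\Omega)>0$ if and only if $0\notin K$. Moreover
$L^{-1}\log a_x\to-V(t)$ when $x/L$ tends to an interior point $t$ of
$\Omega$.
\end{theorem}

The proofs occupy Sections \ref{sec-gen} and \ref{sec-limit}. We now
deduce the lattice case of Theorem \ref{thm-main}.

Consider the box $Q_b=\{|x_j|\le b_j \text{ for all } j\}$. The
exponential Chebyshev inequality gives $\prob(X\in Q_b)\le e^{N/2}Z(b)$.
In the other direction,
$\prob(X\in Q_b)\ge Z(b)\widetilde\prob_b(Q_b)$. \v{S}id\'ak's
inequality \cite{si} states that, for a centered Gaussian vector, the
probability of $Q_b$ is at least the product of the probabilities of
the events $|X_j|\le b_j$. Under $\widetilde\prob_b$ each of these
exceeds $1/2$, by Lemma \ref{lem-det}. Thus
\begin{equation}
  2^{-N}Z(b)\le\prob(X\in Q_b)\le e^{N/2}Z(b).\label{box}
\end{equation}

We need two more standard facts. If $Q$ is a symmetric set, the
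Cameron--Martin formula and Jensen's inequality give
\begin{equation}
  \prob(X-h\in Q)\ge e^{-\|h\|_*^2/2}\,\prob(X\in Q).\label{cm}
\end{equation}
Also, the event $X\ge0$ depends only on the direction of $X$, so it is
independent of $\|X\|_*$. Since $\E\|X\|_*^2=N$,
\begin{equation}
  \prob(X\ge0)\le2\,\prob\big(X\ge0,\ \|X\|_*^2\le2N\big).
  \label{radial}
\end{equation}

\begin{proposition}\label{prop-orth}
There is a vector $h$ with $h\ge a/N$ and $\|h\|_*\le1$, and
\[
  e^{-1/2}(2N)^{-N}Z(a)\le\prob(X\ge0)\le2\,(2eN)^{N/2}Z(a).
\]
\end{proposition}

\proof Let $c$ be the minimizer in (\ref{defa}). If $x\ge0$, the
Cauchy--Schwarz inequality gives
\begin{equation}
  x_j\le c\cdot x\le a_j\|x\|_* .\label{envelope}
\end{equation}
So the event on the right of (\ref{radial}) implies
$X\in Q_{\sqrt{2N}a}$. The upper bound follows from (\ref{box}) and
Lemma \ref{lem-det}.

The bound (\ref{envelope}) is attained. By scaling, $c_j=1$. Increasing
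any coordinate of $c$ preserves the constraints, so $\Sigma c\ge0$. If
$i\ne j$ and $c_i>0$, then $c_i$ may also be decreased, so
$(\Sigma c)_i=0$. Hence $(\Sigma c)_j=c\cdot\Sigma c=a_j^2$. The vector
$h^{(j)}=\Sigma c/a_j$ therefore satisfies
\begin{equation}
  h^{(j)}\ge0,\qquad\|h^{(j)}\|_*=1,\qquad h^{(j)}_j=a_j .\label{hj}
\end{equation}
Take $h=N^{-1}\sum_jh^{(j)}$. Then $X-h\in Q_{a/N}$ implies $X\ge0$.
The lower bound follows from (\ref{cm}), (\ref{box}) and Lemma
\ref{lem-det}. \qed

For $X=f|_{\Lambda_L}$ we have $N=O(L^d)$, and therefore
\begin{equation}
  \log P(L)=\log Z(a)+O(L^d\log L).\label{PZ}
\end{equation}
Together with Theorem \ref{thm-gen}, this proves Theorem \ref{thm-main}
for $G=\Z^d$. \qed

The argument also shows what a persistent field looks like.

\begin{corollary}
Let $G=\Z^d$ and let $\rho$ be regular. Suppose that $x_L/L$ tends to
an interior point $t$ of $\Omega$. Conditionally on $f\ge0$ in
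$\Lambda_L$, the variable $-L^{-1}\log f(x_L)$ converges in probability
to $V(t)$.
\end{corollary}

\proof Put $j=x_L$. The event $E=\{X\ge0,\ \|X\|_*\le N\}$ has
conditional probability at least $1-1/N$. On it, $X_j\le Na_j$ by
(\ref{envelope}). Let $E'=E\cap\{X_j<a_j/N^2\}$. By (\ref{hj}), the
translates of $E'$ by $iN^{-2}h^{(j)}$, $0\le i<N$, are disjoint
subsets of the positive orthant. Each translation multiplies the
Gaussian density on $E'$ by at least $e^{-2}$. So $E'$ has conditional
probability at most $e^2/N$. The last assertion of Theorem
\ref{thm-gen} concludes the proof. \qed

\section{Generating function}\label{sec-gen}

Multiplying the density of $X$ by $\exp(-\sum x_j^2/2b_j^2)$ replaces
$\Sigma^{-1}$ with $\Sigma^{-1}+D_b^{-2}$. Comparing the normalizations
gives the determinant in Lemma \ref{lem-det}. This is the counterpart,
for a real field and a site-dependent tilt, of the bosonic formula of
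\cite{lls}. The tilted covariance is
$(\Sigma^{-1}+D_b^{-2})^{-1}\le D_b^2$, in the sense of quadratic
forms. The scaling inequalities follow from
$\lambda^{-2}(1+u)\le1+\lambda^{-2}u\le1+u$, applied to the eigenvalues
$u\ge0$ of $D_b^{-1}\Sigma D_b^{-1}$. This proves Lemma \ref{lem-det}.

For a stationary field, $c\cdot\Sigma c=\|p\|_\rho^2$ with
$p=\sum c_xe^{ik\cdot x}$. If $K$ has interior points, $\Sigma$ is
therefore invertible. Regularity enters through the following
inequality of Bernstein--Markov type.

\begin{lemma}\label{lem-bm}
Let $\rho$ be regular, and let $p=\sum c_xe^{ik\cdot x}$ be a finite
sum over $x\in L\Omega\cap G$. Suppose that $G=\Z^d$ or that $c\ge0$.
Then
\[
  \sum_x|c_x|\le e^{CL}\|p\|_K,\qquad\|p\|_K\le L^C\|p\|_\rho ,
\]
where $C$ depends only on $\rho$ and $\Omega$.
\end{lemma}

\proof See Appendix \ref{app-bm}.
\medskip

Let $G=\Z^d$. Since also $\|p\|_\rho\le C\|p\|_K$, comparing
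(\ref{defA}) with (\ref{defa}) gives
\begin{equation}
  L^{-C}A_L(x)\le a_x\le CA_L(x).\label{aA}
\end{equation}
Write the determinant formula as
\begin{equation}
  \log Z(a)=\sum_{x\in\Lambda_L}\log a_x
  -\tfrac12\log\det(\Sigma+D_a^2).\label{Zsplit}
\end{equation}
The matrix $\Sigma+D_a^2$ is the Gram matrix of the exponentials
$e^{ik\cdot x}$ for the Euclidean norm
$(\|p\|_\rho^2+\sum a_x^2c_x^2)^{1/2}$. By Gram--Schmidt, its
determinant is the product of the squared distances from each
$e^{ik\cdot x}$ to the span of its predecessors. By Lemma \ref{lem-bm}
and (\ref{aA}), this norm and $\|p\|_L$ differ by a factor between
$L^{-C}$ and $L^C$. The same is then true of the distance and $B_L(x)$.
We conclude that
\begin{equation}
  \log Z(a)=\sum_{x\in\Lambda_L}\big(\log A_L(x)-\log B_L(x)\big)
  +O(L^d\log L).\label{ZAB}
\end{equation}

\section{Infinite volume limit}\label{sec-limit}

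We prove Theorem \ref{thm-gen} in three steps.
\begin{enumerate}
\item $A_L$ and $B_L$ are submultiplicative.
\item The limits (\ref{defVW}) exist, and the sum in (\ref{ZAB})
converges after normalization.
\item The limit vanishes exactly when $0\in K$.
\end{enumerate}

\step{1} By convexity, $L\Omega+L'\Omega=(L+L')\Omega$. Hence
$pp'\in\cp_{L+L'}$ whenever $p\in\cp_L$ and $p'\in\cp_{L'}$. If $p$ and
$p'$ are admissible in (\ref{defA}) for $x$ and $x'$, then $pp'$ is
admissible for $x+x'$. Thus
\begin{equation}
  A_{L+L'}(x+x')\le A_L(x)A_{L'}(x').\label{subA}
\end{equation}
Applying (\ref{subA}) to each term of the product gives
$\|pp'\|_{L+L'}\le\|p\|_L\|p'\|_{L'}$. The order $\prec$ is translation
invariant, so the leading term of $pp'$ is the product of the leading
terms. Therefore
\begin{equation}
  B_{L+L'}(x+x')\le B_L(x)B_{L'}(x').\label{subB}
\end{equation}
Testing with $p=e^{ik\cdot x}$ gives $A_L\le1$ and then $B_L\le1$. The
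definition of $\|p\|_L$ gives $B_L\ge A_L$, and Lemma \ref{lem-bm}
gives $A_L\ge e^{-CL}$.

\step{2} We use the following form of Fekete's lemma.

\begin{lemma}\label{lem-fek}
Let $u_L(x)\ge0$ be defined for $L>0$ and $x\in\Lambda_L$. Suppose that
$u_L\le CL$ for large $L$, and that
$u_{L+L'}(x+x')\ge u_L(x)+u_{L'}(x')$. Then for every interior point
$t$ of $\Omega$, the ratio $u_L(x)/L$ has a limit $U(t)$ as
$L\to\infty$ and $x/L\to t$. Moreover
\[
  \lim_{L\to\infty}L^{-d-1}\sum_{x\in\Lambda_L}u_L(x)
  =\int_\Omega U(t)\,dt .
\]
\end{lemma}

\proof See Appendix \ref{app-fek}.
\medskip

By Step 1 the lemma applies to $-\log A_L$ and to $-\log B_L$. With
(\ref{ZAB}) and (\ref{aA}), this proves both limits in Theorem
\ref{thm-gen}.

\step{3} Suppose that $0\in K$. Every $p$ admissible in (\ref{defA})
has $\|p\|_K\ge p(0)\ge1$. So $A_L=B_L=1$ and $I(K,\Omega)=0$.

Suppose that $0\notin K$. Then $p_0=\prod_i(1+e^{ik_i})/2$ has
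$\|p_0\|_K<1$. The coefficients of $p_0^m$ are nonnegative, they are
indexed by $\{0,\dots,m\}^d$, and the largest is at least
$(m+1)^{-d}$. Fix a closed ball $\Omega'$ in the interior of $\Omega$,
and let $\Lambda'=L\Omega'\cap\Z^d$. Take $m=\lfloor\eps L\rfloor$ with
$\eps$ small. For $x\in\Lambda'$, multiply $p_0^m$ by an exponential so
that its largest coefficient sits at $x$. The result lies in $\cp_L$.
This shows that $a_x^2\le e^{-cL}$ on $\Lambda'$ for large $L$.

Dropping the sites outside $\Lambda'$ increases $Z$, so
$Z(a)\le\det(1+e^{cL}\Sigma')^{-1/2}$, where $\Sigma'$ is the
covariance on $\Lambda'$. Let $\Sigma^K$ be the covariance on
$\Lambda'$ for the spectral measure $(2\pi)^{-d}1_K\,dk$. Lemma
\ref{lem-bm} gives $\Sigma'\ge L^{-C}\Sigma^K$. Since
$0\le\Sigma^K\le1$, concavity of the logarithm gives, for $\lambda>0$,
\[
  \log\det(1+\lambda\Sigma^K)\ge\log(1+\lambda)\,\tr\Sigma^K
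  =\log(1+\lambda)\,\frac{|K|\,|\Lambda'|}{(2\pi)^d}.
\]
Taking $\lambda=L^{-C}e^{cL}$, we obtain $I(K,\Omega)>0$. \qed

\section{A single gap}\label{sec-arc}

We prove Theorem \ref{thm-arc}. Here $\Lambda_n=\{0,\dots,n\}$. Put
$s=\sin(\alpha/2)$ and $\sigma=\cos(\alpha/2)$. Define $F>0$ on $\R$
and $v$ on $[0,1]$ by
\begin{equation}
  \cosh F(x)=\frac{\cosh x}{\sigma},\qquad
  v(t)=\inf_{x\in\R}\big(F(x)-(2t-1)x\big).
\end{equation}
The function $v$ is concave and symmetric about $1/2$, and
$v(1)=-\log\sigma$. We first bound the coefficients of an arbitrary
$p\in\cp_n$, then show that a polynomial with positive coefficients
saturates the bounds, and finally evaluate (\ref{Zsplit}).

\step{1} For complex $k$ let $\zeta=\cos(k/2)/\sigma$, and let
$g(k)=\log|\zeta+\sqrt{\zeta^2-1}|$, on the branch for which $g\ge0$.
The function $g$ is $2\pi$-periodic and continuous. It vanishes on $K$,
is harmonic elsewhere, and equals $|\mathrm{Im}\,k|/2+O(1)$. For
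$p\in\cp_n$, the function $\log|e^{-ink/2}p(k)|-ng(k)$ is subharmonic
off $K$ on the cylinder $\mathbb{C}/2\pi\Z$, and it is bounded above.
The maximum principle gives the Bernstein--Walsh inequality
\[
  |e^{-ink/2}p(k)|\le\|p\|_K\,e^{ng(k)}.
\]
On the line $\mathrm{Im}\,k=-2x$, the point $\zeta$ lies on the ellipse
with semiaxes $\cosh x/\sigma=\cosh F(x)$ and
$|\sinh x|/\sigma\le\sinh F(x)$. The set $g\le F(x)$ corresponds to the
solid ellipse with semiaxes $\cosh F(x)$ and $\sinh F(x)$. Hence
$g\le F(x)$ on that line. Computing $c_j$ by integration along the line
and optimizing over $x$, we get
\begin{equation}
  |c_j|\le e^{nv(j/n)}\|p\|_K .\label{coef}
\end{equation}

\step{2} The matrix
\[
  M=\frac1\sigma\begin{pmatrix}e^{ik/2}&s\,e^{ik/2}\\
  s\,e^{-ik/2}&e^{-ik/2}\end{pmatrix}
\]
has determinant $1$ and trace $2\zeta$. So $\tr M^n=2T_n(\zeta)$, where
$T_n$ is the Chebyshev polynomial. Define
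\[
  q_n(k)=e^{ink/2}\,\tr M^n=\sum_{j=0}^nw_je^{ijk}.
\]
Then $\|q_n\|_K\le2$. This polynomial is Dolph's window \cite{do}. It
is also the partition function of a periodic Ising chain \cite{ly}.
Indeed, expanding the trace shows that $\sigma^nw_j$ is the sum of
$s^{\#\,\text{sign changes}}$ over all arrangements of $j$ plus signs
and $n-j$ minus signs on a ring of $n$ sites. In particular $w_j>0$ and
$w_0=w_n=\sigma^{-n}$.

For $0<j<n$ and $m\ge1$, the number of arrangements with $2m$ sign
changes is
\[
  \frac nm\binom{j-1}{m-1}\binom{n-j-1}{m-1}
  \ge\frac1n\binom jm\binom{n-j}m .
\]
It follows that, for all $0\le j\le n$,
\[
  \sigma^nw_j\ge\frac{s^2}{2n}\sum_{m\ge0}\binom jm\binom{n-j}m s^{2m}.
\]
The last sum is the constant term of $(1+sz)^j(1+s/z)^{n-j}$. The $n+1$
coefficients of this product are positive and log-concave. So for some
$z>0$ the constant term is the largest term, and it is then at least
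$1/(n+1)$ times the product. Write $1+sz=\sigma e^{y-x}$ and
$1+s/z=\sigma e^{y+x}$, so that $y>0$. Eliminating $z$ gives
$\cosh y=\cosh x/\sigma$, that is, $y=F(x)$. The product therefore
equals $\sigma^ne^{nF(x)-(2j-n)x}$, and
\begin{equation}
  w_j\ge\frac{s^2}{2n(n+1)}\,e^{nv(j/n)}.\label{wj}
\end{equation}

\step{3} The polynomial $q_n/w_j$ is admissible in (\ref{defA}). By
(\ref{coef}), (\ref{wj}) and (\ref{aA}),
\[
  \log a_j=-nv(j/n)+O(\log n),
\]
uniformly in $j$. Using (\ref{coef}) again, with Lemma \ref{lem-bm}, we
find $D_a^2\le n^C\Sigma$. So we may replace $\Sigma+D_a^2$ with
$\Sigma$ in (\ref{Zsplit}), at a cost $O(n\log n)$.

The determinant of $\Sigma$ is $\prod_{j=0}^n\tau_j^2$, where $\tau_j$
is the least value of $\|p\|_\rho$ over monic polynomials of degree
$j$. For $j\ge1$, the least value of $\|p\|_K$ over these is at least
$\sigma^j$ by (\ref{coef}). It is at most $2\sigma^j$, by testing with
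$\sigma^jq_j$. Thus
\[
  \log\det\Sigma=n^2\log\sigma+O(n\log n),
\]
in agreement with Widom's asymptotics for arcs \cite{wi}. Since $v$ has
bounded variation, (\ref{PZ}) and (\ref{Zsplit}) now give
\begin{equation}
  \log P(n)=-n^2\Big(\int_0^1v(t)\,dt+\frac12\log\sigma\Big)
  +O(n\log n).\label{almost}
\end{equation}

It remains to compute the integral. Put $\mu=2t-1$. For $0\le\mu<1$,
the infimum defining $v$ is attained at the point $x\ge0$ where
\[
  \mu=F'(x)=\frac{\sinh x}{\sqrt{\sinh^2x+s^2}},
\]
and $dv/d\mu=-x$. We use the symmetry of $v$, integrate by parts twice,
and substitute $u=\tanh x$:
\begin{align*}
  \int_0^1v\,dt-v(1)&=\int_0^1\mu x\,d\mu
  =\frac12\int_0^\infty(1-\mu^2)\,dx\\
  &=\frac12\int_0^1\frac{s^2\,du}{s^2+\sigma^2u^2}
  =\frac{\pi-\alpha}4\tan\frac\alpha2 .
\end{align*}
Inserting this and $v(1)=-\log\sigma$ into (\ref{almost}) proves the
theorem. \qed

\section{Continuous parameter}\label{sec-cont}

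Let $G=\R^d$. By stationarity we may assume that $0$ is an interior
point of $\Omega$. Choose $R\ge1$ with $|k|\le R$ on $K$. Let
$P_\delta(L)$ be the probability that $f\ge0$ on
$L\Omega\cap\delta\Z^d$. For small $\delta$, the sampled field
$f(\delta\,\cdot)$ has a regular spectral measure with support
$\delta K$. The lattice theorem gives
\[
  -L^{-d-1}\log P_\delta(L)\longrightarrow
  I_\delta:=\delta^{-d-1}I(\delta K,\Omega).
\]
Clearly $P(L)\le P_\delta(L)$. We show that, for a constant $C_1$
independent of $\delta$ and for all small $\delta$,
\begin{equation}
  \log P(L)\ge\log P_\delta\big((1+C_1\delta)L\big)-O(L^d\log L).
  \label{sandwich}
\end{equation}
Then all limit points of $-L^{-d-1}\log P(L)$ lie between $I_\delta$
and $(1+C_1\delta)^{d+1}I_\delta$. Letting $\delta\to0$ gives every
assertion of Theorem \ref{thm-main}.

Put $r=\lceil L\rceil$ and $L_1=(1+C_1\delta)L$. Here $C_1$ is chosen
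so that $L\Omega+[-3r\delta,3r\delta]^d\subset L_1\Omega$, and we
require $C_1\delta\le1$. Let $X$ be the restriction of $f$ to the $N$
points of $L_1\Omega\cap\delta\Z^d$. Let $a$ and $h$ be as in
Proposition \ref{prop-orth}. Lemma \ref{lem-bm}, for $G=\R^d$ and
$c\ge0$, gives $a_y\ge e^{-C_0L}$ with $C_0$ independent of $\delta$.
Fix $\delta$ with $\delta R\le e^{-C_0-2}$. From now on constants may
depend on $\delta$, and $L$ is large.

For $x\in L\Omega$, choose in each coordinate the $2r$ consecutive
points of $\delta\Z$ whose middle interval contains that coordinate of
$x$. Let $Y(x)$ be the resulting grid, and put
\[
  \hat a(x)=\max_{y\in Y(x)}a_y\ge e^{-C_0L}.
\]

\step{1} \emph{A positive shift.} The Cameron--Martin space of $f$
consists of the real functions $\int e^{ik\cdot x}\phi\,d\rho$, with
norm $\|\phi\|_\rho$. The vector $h$ extends to such a function,
$h(x)=\E[f(x)\,X\cdot\Sigma^{-1}h]$, of norm at most $1$.

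Let $\varphi$ be the convolution of $r$ uniform densities on
$[-\delta/2,\delta/2]^d$ and one uniform density on
$[-2r\delta,2r\delta]^d$. It is supported in $[-3r\delta,3r\delta]^d$
and equals $(4r\delta)^{-d}$ on $[-r\delta,r\delta]^d$. Since
$|\hat\varphi|\le1$, the function $H=h*\varphi$ also has norm at most
$1$.

For $k\in K$, $m\in\Z^d$ and $k_m=k+2\pi m/\delta$, we have
\[
  |\hat\varphi(k_m)|
  \le\prod_{i:\,m_i\ne0}
  \Big|\frac{\sin(\delta k_i/2)}{\delta k_i/2+\pi m_i}\Big|^r
  \le\prod_{i:\,m_i\ne0}\Big(\frac{\delta R}{|m_i|}\Big)^r .
\]
By Poisson summation,
\[
  \delta^d\sum_{y\in\delta\Z^d}e^{ik\cdot y}\varphi(x-y)
  =\sum_m\hat\varphi(k_m)e^{ik_m\cdot x}.
\]
The terms with $m\ne0$ add up to at most $C(\delta R)^r$. Integrating
against $\phi\,d\rho$ gives
\[
  \Big|H(x)-\delta^d\sum_yh(y)\varphi(x-y)\Big|
  \le C(\delta R)^r\le Ce^{-2L}\hat a(x).
\]
For $x\in L\Omega$, every $y$ that contributes lies in $L_1\Omega$,
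where $h(y)\ge a_y/N$. Hence
\begin{equation}
  H(x)\ge L^{-C}\hat a(x),\qquad x\in L\Omega.\label{Hlow}
\end{equation}

\step{2} \emph{Interpolation.} For the nodes $-r+1,\dots,r$ and
$t\in[0,1]$, the product $\prod_i|t-i|$ is at most $(r!)^2$, also when
one factor is omitted. Moreover
$\prod_{i\ne j}|j-i|\ge r!\,(r-1)!$. So each Lagrange basis polynomial
is bounded by $r$ on $[0,1]$. With mesh $\delta$, the interpolation
error in the middle interval is at most $\delta^{2r}$ times the
supremum of the derivative of order $2r$.

Interpolating in one coordinate after another, we obtain
\begin{equation}
  |f(x)|\le(2r^2)^d\Big(\max_{y\in Y(x)}|f(y)|+d\,\delta^{2r}S\Big),
  \qquad S=\max_i\sup_\Delta|\partial_i^{2r}f|,\label{interp}
\end{equation}
where $\Delta\supset L_1\Omega$ is a cube of side $CL$. By Sobolev's
inequality,
\[
  S^2\le J:=C\sum_i\sum_{|\nu|\le d}\int_\Delta
  |\partial^\nu\partial_i^{2r}f|^2 ,\qquad \E J\le CL^dR^{4r}.
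\]
As $J$ is a nonnegative quadratic form in a Gaussian field,
$\E\exp(J/4\E J)\le\sqrt2$. Therefore $S\le e^LR^{2r}$ outside an event
of probability at most $\exp(-e^L)$. When this bound holds,
$\delta^{2r}S\le e^{-L}\hat a(x)$.

\step{3} By (\ref{Hlow}) and (\ref{interp}), there is $C_2$ such that
$X\in Q_{L^{-C_2}a}$ and $S\le e^LR^{2r}$ together imply $|f|\le H$ on
$L\Omega$. Inequality (\ref{cm}) holds for the field $f$ and the shift
$H$. With (\ref{box}) and Lemma \ref{lem-det} it gives
\begin{align*}
  P(L)&\ge\prob\big(|f-H|\le H\text{ on }L\Omega\big)\\
  &\ge e^{-1/2}\Big(2^{-N}L^{-C_2N}Z(a)-\exp(-e^L)\Big).
\end{align*}
By Proposition \ref{prop-orth},
$\log Z(a)=\log P_\delta(L_1)+O(L^d\log L)$, which is $O(L^{d+1})$. So
the subtracted term is negligible, and (\ref{sandwich}) follows. \qed

\appendix
\section{Appendices}

\subsection{Proof of Lemma \ref{lem-bm}}\label{app-bm}

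We may assume $p\ne0$. Let $m=\|p\|_K$ and $S=\sum|c_x|\ge m$. There is
$k_*\in[-\pi,\pi]^d$ with $S\le L^C|p(k_*)|$. On the lattice this holds
because every coefficient is bounded by $\max|p|$. For $c\ge0$, take
$k_*=0$.

Let $k_0\in K$ be a point where $|p|=m$, chosen in $[-\pi,\pi]^d$ in
the lattice case. Write $k=k_0+Tz$, where the linear map $T$ takes
$[0,1]^d$ onto a parallelepiped $O\Pi$ with $k_0+O\Pi\subset K$. The
norms of $T$ and $T^{-1}$ do not depend on $k_0$. Fix $r\ge2$, also
independent of $k_0$, so that the coordinates of $k_*$ satisfy
$|z_i|\le r/2$. On the polydisc $|z_i|\le r$ we have
\[
  \log(|p|/m)\le M:=\log(S/m)+CL,
\]
and on $[0,1]^d$ we have $\log(|p|/m)\le0$.

Let $\omega$ be the harmonic measure of the circle $|\zeta|=r$ in the
disc slit along $[0,1]$, extended by zero to the slit. The
two-constants theorem \cite{ra} says that a nonnegative superharmonic
function on the disc that is at least $\lambda$ on $[0,1]$ is at least
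$\lambda(1-\omega)$ everywhere. Apply it to $M-\log(|p|/m)$, one
variable at a time. This gives
\begin{equation}
  \log\frac{|p|}{m}\le M\Big[1-\prod_i\big(1-\omega(z_i)\big)\Big].
  \label{twoconst}
\end{equation}
At $k_*$ the bracket is at most a constant $\theta<1$. Hence
\[
  \log(S/m)-C\log L\le\theta\big(\log(S/m)+CL\big).
\]
This proves the first inequality, and it shows that $M\le CL$.

Near the tip of the slit, $\omega(\zeta)\le C|\zeta|^{1/2}$. So
(\ref{twoconst}) gives $|p|\le Cm$ on the complex ball of radius
$L^{-2}$ about $k_0$. By Cauchy's estimates, $|p|\ge m/2$ on the real
ball of radius $cL^{-2}$ about $k_0$. The second regularity condition
now gives $\|p\|_\rho^2\ge cm^2L^{-2\kappa}$. \qed

\subsection{Proof of Lemma \ref{lem-fek}}\label{app-fek}

Let $U(t)$ be the upper limit of $u_L(x)/L$ as $L\to\infty$ and
$x/L\to t$. Let $\eta$ be the distance from $t$ to $\partial\Omega$,
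and let $0<\eps<1$. Choose $\ell$ and $y\in\Lambda_\ell$ with
$|y/\ell-t|\le\eps\eta/2$ and $u_\ell(y)\ge\ell\,(U(t)-\eps)$.

Suppose that $|x/L-t|\le\eps\eta/2$. Put
$m=\lfloor(1-\eps)L/\ell\rfloor$, $L'=L-m\ell$ and $x'=x-my$. Then
$L'\ge\eps L$, and
\[
  |x'-L't|\le|x-Lt|+m|y-\ell t|\le\eps\eta L\le\eta L'.
\]
So $x'\in\Lambda_{L'}$, and
$u_L(x)\ge m\,u_\ell(y)+u_{L'}(x')\ge m\,u_\ell(y)$. The lower limit is
thus at least $(1-\eps)(U(t)-\eps)$, which proves the first claim.

The normalized sum is the integral of the step function
$t\mapsto u_L(\lfloor Lt\rfloor)/L$, set to zero where it is undefined.
This function is bounded, has uniformly bounded support, and converges
off $\partial\Omega$. Dominated convergence gives the second claim.
\qed

\subsection{The case of a power-law zero}\label{app-power}

We prove Theorem \ref{thm-power}. It is enough to consider
$X=(f(1),\dots,f(n))$. Put $\beta=|K|/2\pi$ and fix a small $\eps>0$.

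\emph{Upper bound.} Let $\psi\ge0$ be smooth, supported in $(0,1)$, and
equal to $1$ on $[\eps/4,1-\eps/4]$. For $|k|\le\pi$ and every $l$,
\[
  \Big|\sum_x\psi(x/n)e^{ikx}\Big|\le C_l\,n\,(1+n|k|)^{-l}.
\]
Since $w\le C|k|^\gamma$, the variable $\sum_x\psi(x/n)X_x$ has
variance at most $Cn^{1-\gamma}$. On the event in (\ref{radial}), it is
therefore at most $Cn^{1-\gamma/2}$, by Cauchy--Schwarz. All its terms
are nonnegative. Hence there is a set $S$ of at least $(1-\eps)n$ sites
on which $0\le X_x\le b:=C_\eps n^{-\gamma/2}$. By (\ref{box}) and a
union bound over $S$,
\[
  \prob(X\ge0)\le C^n\max_S\det(1+b^{-2}\Sigma_S)^{-1/2},
\]
where $\Sigma_S$ is the covariance on $S$.

Szeg\H{o}'s theorem \cite{gs} states that the empirical distribution of
the eigenvalues of $\Sigma$ converges to the distribution of $w$ under
$dk/2\pi$. So for some $\tau>0$ and all large $n$, at least
$(\beta-\eps)n$ eigenvalues exceed $\tau$. By interlacing, at least
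$(\beta-2\eps)n$ eigenvalues of $\Sigma_S$ do. Thus
\[
  \log\prob(X\ge0)\le-\tfrac12(\beta-2\eps)\gamma\,n\log n+O(n).
\]

\emph{Lower bound.} Let $h(x)=\int e^{ikx}\phi\,d\rho$, where $\phi w$
equals $4\pi n^{1-\gamma/2}$ for $1/2n\le|k|\le1/n$, and $\phi=0$
elsewhere. Since $\cos1>1/2$, we have $h(x)\ge n^{-\gamma/2}$ for
$1\le x\le n$. Also $\|h\|_*^2\le\|\phi\|_\rho^2\le Cn$. By (\ref{cm})
and (\ref{box}),
\[
  \prob(X\ge0)\ge C^{-n}\det(1+n^\gamma\Sigma)^{-1/2}.
\]

Choose a smooth periodic $\tilde w\ge w$, supported on finitely many
intervals of total length at most $2\pi(\beta+\eps)$. Its Toeplitz
matrix $\widetilde\Sigma$ satisfies $\Sigma\le\widetilde\Sigma$. Put
$m=\lceil(1+\eps)n\rceil$. Let $\Sigma^\circ$ be the $n\times n$ matrix
obtained by replacing the integral defining $\widetilde\Sigma$ with its
Riemann sum over the points $2\pi j/m$.

The matrix $\Sigma^\circ$ is a corner of a circulant. It has norm at
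most $\max\tilde w$ and rank at most $(\beta+\eps)m+O(1)$. The entries
of $\Sigma^\circ-\widetilde\Sigma$ are sums of Fourier coefficients of
$\tilde w$ of index at least $\eps n$ in absolute value. So this
difference is smaller in norm than any power of $1/n$. For large $n$ we
get
\[
  \log\det(1+n^\gamma\Sigma)\le\log\det(2+n^\gamma\Sigma^\circ)
  \le(\beta+\eps)(1+\eps)\gamma\,n\log n+O(n).
\]
Letting $\eps\to0$ in the two bounds gives the limit $-\beta\gamma/2$.
\qed

\end{document}
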